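\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Ga}{{\bf G}_{\rm a}}
\newcommand{\Gm}{{\bf G}_{\rm m}}
\newcommand{\A}{{\bf A}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\z}{{\bf z}}
\newcommand{\kz}{k[{\bf z}]}
\newcommand{\sm}{\setminus}

\begin{document}

\title{The threefolds $xy=f(z_1,z_2)$ and multiplicative group actions on affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gupta's theorem (2014) states that Asanuma's threefold $x^dy=f(z_1,z_2)$, where $f$ is a nontrivial line in positive characteristic, is not an affine space when $d\geq 2$. We settle the remaining case $d=1$. As a consequence, every action of the multiplicative group on affine three-space is linearizable over an arbitrary field.
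\end{abstract}

\section{Introduction}\label{sect:intro}

In what follows, $k$ is a field of characteristic $p\geq 0$, and $\kz =k[z_1,\ldots ,z_n]$ is a polynomial ring with $n\geq 1$. For a domain $R$, we write $R^*$ for its unit group, $Q(R)$ for its field of fractions, and $R^{[j]}$ for a polynomial ring in $j$ variables over $R$. With each $f\in \kz $ we associate the ring
$$
S(f)=k[x,y,z_1,\ldots ,z_n]/(xy-f).
$$
Suppose that $n=2$. We call $f$ a {\it line} if $\kz /(f)\simeq k^{[1]}$, and a {\it coordinate} if $\kz =k[f,f']$ for some $f'$. A line which is not a coordinate is said to be {\it nontrivial}. There are no nontrivial lines when $p=0$, by Abhyankar--Moh~\cite{AM} and Suzuki~\cite{Suzuki}. When $p>0$, Segre~\cite{Segre} and Nagata~\cite{Nagata} found examples such as $z_1^{p^2}+z_2+z_2^{qp}$, where $q>1$ is prime to $p$.

An action of the multiplicative group $\Gm $ on $\A ^j_k$ is the same thing as a $\Z $-grading of the $k$-algebra $k^{[j]}$. It is {\it linearizable} if $k^{[j]}$ is generated by $j$ homogeneous elements. Kaliman, Koras, Makar-Limanov and Russell~\cite{KKMR} proved that all $\Gm $-actions on $\A ^3_{\bf C}$ are linearizable (see \cite{KR} for other fields of characteristic zero). In positive characteristic, Asanuma~\cite{As2} gave non-linearizable torus actions in every dimension $j\geq 4$, while the case $j=3$ has been open.

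Asanuma's work is based on the threefolds $x^dy=f(z_1,z_2)$, where $d\geq 1$ and $f$ is a nontrivial line. Their cylinders are isomorphic to $\A ^4_k$ (cf.~\cite{As1}, \cite{G2}), and he asked whether they are isomorphic to $\A ^3_k$. A positive answer would give a non-linearizable action on $\A ^3_k$, and a negative one a counterexample to Zariski cancellation. Gupta \cite{G1}, \cite{G2} gave the negative answer for $d\geq 2$. The invariants used in her proofs are trivial when $d=1$ (cf.~Section~\ref{sect:rmk}), and this case was left undecided; see \cite[Section 4]{SK}. Our main result decides it.

\begin{thm}\label{thm:main}
Let $k$ be any field and $f\in k[z_1,z_2]$. Then $S(f)\simeq k^{[3]}$ if and only if $f$ is a coordinate of $k[z_1,z_2]$.
\end{thm}

We obtain this from a necessary condition which is valid for every $n$.

\begin{thm}\label{thm:curves}
Assume that $k$ is algebraically closed, and that $f\in \kz $ satisfies $S(f)\simeq k^{[n+1]}$. Then there exist a finitely generated separable extension field $K$ of $k(\z )$ and a homomorphism $\phi :\kz \to K[s]$ of $k$-algebras such that
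\begin{equation}\label{eq:phi}
\phi (z_l)|_{s=0}=z_l\ \ (1\leq l\leq n),\qquad
\phi (\kz )\not\subset K,\qquad
\deg _s\phi (f)\leq 1.
\end{equation}
\end{thm}

In other words, $\A ^n_k$ is dominated by a separable family of polynomial curves on which $f$ has degree at most one. Separability is essential, since every fiber of $z_1^{p^2}+z_2+z_2^{qp}$ over a point of $k$ is an affine line.

The homomorphism $\phi $ is produced by the method of initial forms. Derksen, Hadas and Makar-Limanov~\cite{DHM} assigned to the parameter of a $\Ga $-action the critical weight at which it first appears in an initial form. Kuroda~\cite{Kuroda} observed that no group law is needed: the construction applies to a homomorphism into a polynomial ring, and preserves the absence of the parameter. We apply it to a homomorphism into a Laurent polynomial ring over a valuation ring, where it preserves a bound on the pole of $f$. Most of the work lies in finding this homomorphism. We extract it from a rational equivalence of cycles on the space of formal loops in $xy=f$, and counting modulo $p$ gives separability.

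Grade $S(f)$ by $\deg x=1$, $\deg y=-1$ and $\deg z_l=0$. Theorem~\ref{thm:main} shows that this grading is linearizable whenever $S(f)\simeq k^{[3]}$. A second use of initial forms reduces the linearization problem to exactly these gradings, and yields the following theorem.

\begin{thm}\label{thm:lin}
Over any field $k$, every $\Gm $-action on $\A ^3_k$ is linearizable.
\end{thm}

Theorems~\ref{thm:main} and \ref{thm:lin} are new for $p>0$. The proofs are uniform in $p$, and use neither \cite{AM}, \cite{Suzuki} nor \cite{KKMR}. We also get new counterexamples to cancellation.

\begin{cor}\label{cor:cancel}
If $f\in k[z_1,z_2]$ is a nontrivial line, then $S(f)^{[1]}\simeq k^{[4]}$, but $S(f)\not\simeq k^{[3]}$.
\end{cor}

The second assertion follows from Theorem~\ref{thm:main}. The first is the known result quoted above, and can be seen as follows. Choose $\tau \in \kz $ and polynomials $\zeta _1,\zeta _2$ in one variable with $z_l\equiv \zeta _l(\tau )\pmod f$. For a new variable $w$, put $w'=w+\tau $ and $z_l'=z_l-\zeta _l(w')$. Then $\kz [w]=k[z_1',z_2',w']$, and the ideals $(f,w)$ and $(z_1',z_2')$ of this ring coincide. Hence $S(f)[w/x]=k[x,w',z_1'/x,z_2'/x]$.

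\section{Proof of Theorem~\ref{thm:curves}}\label{sect:curves}

In this section, $k$ is algebraically closed and $S(f)\simeq k^{[n+1]}$. In particular, $f\neq 0$. Let $r$ and $m$ be positive integers, to be chosen in Lemma~\ref{lem:vanish}. Consider the Laurent series
$$
x(t)=\sum _{i\geq -r}x_it^i,\quad
y(t)=\sum _{i\geq -r}y_it^i,\quad
z_l(t)=\sum _{i\geq -r}z_{l,i}t^i,\quad
g(t)=\sum _{i\geq -2r}g_it^i
$$
with indeterminate coefficients. Let $M$ be the affine space with coordinates $x_i,y_i,z_{l,i}$, and $N$ the one with coordinates $g_i,z_{l,i}$. For $a,b\geq -r$, let $M_{a,b}\subset M$ be defined by $x_i=0$ for $i<a$ and $y_i=0$ for $i<b$. Let $N_e\subset N$ be defined by $g_i=0$ for $i<e$. The substitution $g(t)=x(t)y(t)$ gives a morphism
$$
\mu _{a,b}:M_{a,b}\to N_{a+b}.
$$

We consider only closed subschemes of $M$ and $N$ defined by finitely many equations, and call the integral ones {\it subvarieties}. Finitely many such subschemes and rational functions involve only finitely many coordinates. Adding free coordinates does not affect irreducible components, their multiplicities, or orders of vanishing. Hence every computation with cycles below takes place on schemes of finite type, and \cite[Chapter 1]{Fulton} applies. We write $\dv _V(h)$ for the divisor of $h\in k(V)^*$ on a subvariety $V$.

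The morphism $\mu _{a,b}$ is flat. Indeed, keep the first $q$ coefficients of $t^{-a}x(t)$, $t^{-b}y(t)$ and $t^{-a-b}g(t)$. Apart from the coordinates $z_{l,i}$, we obtain the multiplication map $\A ^{2q}\to \A ^q$ of the ring $k[t]/(t^q)$. Its fiber over zero is a union of linear spaces of dimension $q$. Its components therefore form a homogeneous regular sequence, which gives flatness. Thus the pull-back $\mu _{a,b}^*$ of cycles is defined.

\begin{lem}\label{lem:pascal}
Let $V$ be a subvariety of $N_{a+b}$.

\noindent{\rm (i)} If $V\not\subset N_{a+b+1}$, then $W=\mu _{a,b}^{-1}(V)$ is integral, and
$$
\dv _W(x_a^eh)=e\,\mu _{a+1,b}^*\dv _V(g_{a+b})+\mu _{a,b}^*\dv _V(h)
$$
for all $e\in \Z $ and $h\in k(V)^*$.

\noindent{\rm (ii)} If $V\subset N_{a+b+1}$, then $\mu _{a,b}^*[V]=\mu _{a+1,b}^*[V]+\mu _{a,b+1}^*[V]$.
\end{lem}
\begin{proof}
(i) Let $U$ be the group scheme of invertible power series in $t$. On $M_{a,b}$ we have $g_{a+b}=x_ay_b$, and the pair $(t^{-a}x(t),\mu _{a,b})$ gives an isomorphism
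\begin{equation}\label{eq:triv}
M_{a,b}\cap \{ x_ay_b\neq 0\} \simeq U\times (N_{a+b}\sm N_{a+b+1}).
\end{equation}
So $W$ becomes integral after inverting $g_{a+b}$. By flatness, $g_{a+b}$ is not a zero divisor on $W$. Hence $W$ is integral. The zero scheme of $x_a$ on $W$ is $\mu _{a+1,b}^{-1}(V\cap N_{a+b+1})$. If $h$ is regular, its zero scheme on $W$ is the inverse image of its zero scheme on $V$. The formula now follows from \cite[Lemma 1.7.1]{Fulton} by additivity.

(ii) Write $N_{a+b}=\A ^1\times N_{a+b+1}$, and put $V^+=\A ^1\times V$. Then $[V]=\dv _{V^+}(g_{a+b})$. By (i), $\mu _{a,b}^*[V]$ is the divisor of $x_ay_b$ on $\mu _{a,b}^{-1}(V^+)$, and the divisor of $x_a$ is $\mu _{a+1,b}^*[V]$. By symmetry, the divisor of $y_b$ is $\mu _{a,b+1}^*[V]$.
\end{proof}

Let $N'\subset N$ be the closed subscheme on which the coefficients of $t^i$ in $g(t)-f(\z (t))$ vanish for all $i<m$, and put
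$$
J=\mu _{-r,-r}^{-1}(N').
$$
Let $V_0\subset N'$ be defined by $z_{l,i}=0$ for all $l$ and all $i<0$. This is an affine space with coordinates $z_{l,i}$ for $i\geq 0$ and $g_i$ for $i\geq m$. It lies in $N_0$. It does not lie in $N_1$, since $g_0=f(z_{1,0},\ldots ,z_{n,0})$ on $V_0$. Therefore
$$
Z_i=\mu _{i,-i}^{-1}(V_0)\qquad (-r\leq i\leq r)
$$
are distinct subvarieties of $J$. Note that $Z_0$ is the subscheme of $J$ on which $x(t)$, $y(t)$ and $\z (t)$ have no pole.

The next lemma is where we use the isomorphism $S(f)\simeq k^{[n+1]}$.

\begin{lem}\label{lem:vanish}
For suitable $r$ and $m$, there exist a subvariety $W$ of $J$ and a nonzero regular function $c$ on $W$ such that $\dv _W(c)=[Z_0]$.
\end{lem}
\begin{proof}
Put $v=(x,y,\z )$ and $P=xy-f$. By assumption, there are polynomial maps $F:\A ^{n+2}\to \A ^{n+1}$, $G:\A ^{n+1}\to \A ^{n+2}$ and $H:\A ^{n+2}\to \A ^{n+2}$ with
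\begin{equation}\label{eq:FGH}
P\circ G=0,\qquad F\circ G={\rm id},\qquad v=G(F(v))+P(v)H(v).
\end{equation}
Expanding the identity $P(v-P(v)H(v))=0$, we get
\begin{equation}\label{eq:grad}
\nabla P\cdot H\equiv 1\pmod P.
\end{equation}
Take $r=\deg G$ and $m\geq r\deg H$. Let $c$ be the coefficient of $t^{-1}$ in the first component of $F(v(t))$. Let $W'$ be the closed subscheme of $J$ on which $F(v(t))-ct^{-1}e_1$ has no pole, where $e_1=(1,0,\ldots ,0)$. On $J$, the series $P(v(t))H(v(t))$ has no pole. By (\ref{eq:FGH}), a point $v(t)$ of $J$ with values in any $k$-algebra thus has no pole if and only if $F(v(t))$ has none. Hence
\begin{equation}\label{eq:cut}
W'\cap \{ c=0\} =Z_0
\end{equation}
as schemes.

We show that $Z_0$ can be moved inside $W'$. Let $R$ be the coordinate ring of $Z_0$, and $v^0\in R[[t]]^{n+2}$ its universal point. Put $\epsilon =P(v^0)\in t^mR[[t]]$ and $\Lambda =R[s][[t]]$, and define
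\begin{align*}
w(s)&=G(F(v^0)+st^{-1}e_1)\in t^{-r}\Lambda ^{n+2},\\
v^s&=w(s)+\epsilon \bigl( H(w(s))+H(v^0)-H(w(0))\bigr) .
\end{align*}
By (\ref{eq:FGH}), $v^s$ specializes to $v^0$ at $s=0$, and the components of $H(v^0)-H(w(0))$ lie in $\epsilon R[[t]]$. Since $P(w(s))=0$, Taylor expansion at $w(s)$ and (\ref{eq:grad}) give an integer $m_0$, depending only on the degrees of $P,F,G,H$, with the following properties. The components of $v^s-w(s)$ and of $F(v^s)-F(w(s))$ lie in $\epsilon t^{-m_0}\Lambda $, and
$$
P(v^s)-\epsilon \in \epsilon ^2t^{-m_0}\Lambda .
$$
Require also that $m\geq m_0$. As $F(w(s))=F(v^0)+st^{-1}e_1$, the point $v^s$ defines a morphism $Z_0\times \A ^1\to W'$. It is the inclusion at $s=0$, and it pulls $c$ back to $s$. Let $W$ be an irreducible component of $W'$ containing its image, with the reduced structure. Then $Z_0\subset W$ and $c\neq 0$ on $W$. By (\ref{eq:cut}), the zero scheme of $c$ on $W$ is $Z_0$.
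\end{proof}

We fix such $r$ and $m$. We shall use the following theorem of Fulton, MacPherson, Sottile and Sturmfels \cite[Theorem 1]{FMSS}, which holds in any characteristic (see also \cite{Totaro}).

\smallskip
\noindent ($\ast $) {\it Let a connected solvable linear algebraic group $\Gamma $ act on a scheme $Y$ of finite type over $k$. Then the Chow group of $Y$ is the free abelian group on the $\Gamma $-stable subvarieties, modulo the divisors of rational eigenfunctions on $\Gamma $-stable subvarieties.}
\smallskip

\begin{prop}\label{prop:key}
There exist a subvariety $V$ of $N'\cap N_{-1}$ containing $V_0$ as a prime divisor, and $h\in k(V)^*$, such that the integer $\ord _{V_0}(h)$ is nonzero in $k$.
\end{prop}
\begin{proof}
Define a homomorphism $\Phi $ from the group of cycles on $M$ to $\Z $ by $\Phi ([Z_i])=(-1)^i$, and $\Phi ([Z])=0$ for all other subvarieties $Z$. We claim that, for each subvariety $V'$ of $N_{a+b}$,
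\begin{equation}\label{eq:Phi}
\Phi (\mu _{a,b}^*[V'])=
\begin{cases}
(-1)^a&\text{if $V'=V_0$ and $a+b=0$},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
By flatness, each component of $\mu _{a,b}^{-1}(V')$ dominates $V'$. So no $Z_i$ occurs unless $V'=V_0$, in which case $a+b\leq 0$. For $a+b=0$, the claim is the definition of $\Phi $. For $a+b=-1$, Lemma~\ref{lem:pascal} (ii) gives the value $(-1)^{a+1}+(-1)^a=0$. The same lemma gives the value zero for $a+b<-1$ by descending induction.

The group $U$ acts on $J$ by $u\cdot (x,y,\z )=(ux,u^{-1}y,\z )$, and $Z_0$ is stable. On the first $q$ coefficients of these series, $U$ acts through the connected commutative group $(k[t]/(t^q))^*$. Apply ($\ast $) to this group, with $q$ so large that $J$ and the data of Lemma~\ref{lem:vanish} involve no other coefficients. We get
$$
[Z_0]=\sum _j\dv _{W_j}(h_j),
$$
where each $W_j$ is a $U$-stable subvariety of $J$ and $h_j$ is an eigenfunction. Since $\Phi ([Z_0])=1$, there is an index $j$ for which $\delta =\Phi (\dv _{W_j}(h_j))$ is nonzero in $k$.

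Then $W_j$ contains some $Z_i$, so $x(t)$ and $y(t)$ are nonzero at its generic point. Let $a$ and $b$ be their orders in $t$ at that point. In (\ref{eq:triv}), $U$ acts by translation on the first factor. By Lemma~\ref{lem:pascal} (i), it follows that $W_j=\mu _{a,b}^{-1}(V)$ for a subvariety $V$ of $N_{a+b}$ not contained in $N_{a+b+1}$. We have $V\subset N'$, because $W_j\subset J$. Every character of $(k[t]/(t^q))^*$ is a power of $u\mapsto u(0)$. Hence $h_j=x_a^eh'$ with $e\in \Z $ and $h'\in k(V)^*$. By Lemma~\ref{lem:pascal} (i) and (\ref{eq:Phi}), $V_0$ must be a prime divisor of $V$, and one of the following holds:
\begin{align*}
a+b&=0 &&\text{and}& \delta &=(-1)^a\ord _{V_0}(h');\\
a+b&=-1 &&\text{and}& \delta &=(-1)^{a+1}e\ord _{V_0}(g_{-1}).
\end{align*}
In both cases $V\subset N_{-1}$. We take $h=h'$ in the first case and $h=g_{-1}$ in the second.
\end{proof}

We can now prove Theorem~\ref{thm:curves}. Take $V$ and $h$ as in Proposition~\ref{prop:key}. Retain a finite set of coordinates containing the $z_{l,i}$ with $i\leq 0$ and all those needed to define $N'$, $V$, $V_0$ and $h$, and set the others equal to zero. Then $V$ and $V_0$ are of finite type. Identifying $z_{l,0}|_{V_0}$ with $z_l$, we regard $k(V_0)$ as a purely transcendental extension of $k(\z )$. By \cite[Example 1.2.3]{Fulton},
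$$
\ord _{V_0}(h)=\sum _D[k(D):k(V_0)]\ord _D(h),
$$
where $D$ runs through the prime divisors over $V_0$ in the normalization of $V$. Hence $[k(D):k(V_0)]$ is nonzero in $k$ for some $D$. The field $K=k(D)$ is then separable over $k(V_0)$, and so over $k(\z )$.

Let $O$ be the local ring at $D$, and $\nu $ its valuation. We have $z_l(t)\in O[t^{\pm 1}]$. Since $V\subset N'\cap N_{-1}$, we also have
\begin{equation}\label{eq:pole}
f(\z (t))\in t^{-1}O[t].
\end{equation}
The coefficients $z_{l,-j}$ with $j\geq 1$ vanish on $V_0$. They do not all vanish on $V$, since they define $V_0$ in $N'$. As in \cite{DHM} and \cite{Kuroda}, we take the critical weight
$$
\lambda =\min \Bigl\{ \frac{\nu (z_{l,-j})}{j}\Bigm| 1\leq l\leq n,\ 1\leq j\leq r\Bigr\} ,
$$
which is a positive rational number. Adjoining a root of a uniformizer does not change the residue field, so we may assume that $\nu (\theta )=\lambda $ for some $\theta \in O$. By the choice of $\lambda $,
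$$
z_l(\theta /s)=\sum _iz_{l,i}\theta ^is^{-i}
$$
has coefficients in $O$. Let $\phi (z_l)$ be its image in $K[s^{\pm 1}]$. The terms with $i>0$ disappear, so $\phi (z_l)$ lies in $K[s]$ and has constant term $z_l$. A term attaining $\lambda $ survives, so $\phi (\kz )\not\subset K$. Finally, $\phi (f)$ is the image of $f(\z (\theta /s))$, which has degree at most one in $s$ by (\ref{eq:pole}). This proves Theorem~\ref{thm:curves}.

\section{Proof of Theorem~\ref{thm:main}}\label{sect:main}

We use two classical facts, valid for any field $E$. A normal $E$-subalgebra of $E^{[j]}$ of transcendence degree one is isomorphic to $E^{[1]}$ (cf.~\cite{AEH}, \cite{Zaks}). An $E$-algebra which becomes a polynomial ring in one variable over a separable closure of $E$ is isomorphic to $E^{[1]}$ (cf.~\cite{G3}). By specialization, the separable closure may be replaced here by any finitely generated separable extension field.

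The first lemma follows the $K$-theoretic argument of Gupta~\cite{G2}.

\begin{lem}\label{lem:line}
If $n=2$ and $S(f)\simeq k^{[3]}$, then $f$ is a line.
\end{lem}
\begin{proof}
Put $B=S(f)$ and $C=\kz /(f)$. Then $B[x^{-1}]=k[x^{\pm 1},\z ]$ and $B/xB=C[y]$. The units of $B[x^{-1}]$ are scalar multiples of powers of $x$, so $x$ is irreducible in the UFD $B$. Hence $C$ is a domain. It is smooth over $k$ by the Jacobian criterion for $B$. Consider the localization sequence
$$
K_{i+1}(B[x^{-1}])\to K_i(C[y])\to K_i(B)\to K_i(B[x^{-1}]).
$$
By \cite{Quillen}, we have $K_i(C[y])=K_i(C)$, $K_i(B)=K_i(k)$ and $K_{i+1}(B[x^{-1}])=K_{i+1}(k)\oplus K_i(k)\cdot x$. The last map is thus injective, and the natural map $K_i(k)\to K_i(C)$ is surjective. For $i=0,1$, this gives $\Pic C=0$ and $C^*=k^*$.

All of this remains true after extending $k$. In particular, $\bar k\otimes C\simeq \bar k^{[1]}$, so the regular projective model of $C$ has just one point at infinity. By the second fact above, we may assume that $k$ is separably closed. Then $\spec C$ has a rational point, whose ideal is generated by some $w\in C$. The function $w$ has a pole at infinity, so this point is its only zero on the projective model. Hence $w$ has degree one, and $C=k[w]$.
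\end{proof}

Next, we record a graded form of the criterion of Russell--Sathaye~\cite{RS}. The grading is allowed to be trivial.

\begin{lem}\label{lem:RS}
Let $A\subset B$ be $\Z $-graded domains, where $A$ is a UFD and $B$ is a finitely generated $A$-algebra. Suppose that $B\subset Q(A)[u]$ for a homogeneous $u\in B$ transcendental over $A$. Assume the following for each homogeneous prime element $\pi $ of $A$:

\noindent{\rm (a)} $\pi B$ is a prime ideal, and $\pi B\cap A=\pi A$;

\noindent{\rm (b)} every homogeneous element of $B/\pi B$ algebraic over $A/\pi A$ lies in $A/\pi A$.

\noindent Then $B=A[u']$ for some homogeneous $u'$.
\end{lem}
\begin{proof}
For homogeneous $b\in B$, the ideal $\{ h\in A\mid hb\in A[u]\} $ is nonzero and graded. So there is a homogeneous $h\in A\sm \{ 0\} $ such that $D=h\,\partial /\partial u$ preserves $B$. If $u$ is algebraic over $A/\pi A$ modulo some homogeneous prime $\pi $, then $u=\alpha +\pi u_1$ with homogeneous $\alpha \in A$ and $u_1\in B$, by (b). Then $Du_1=h/\pi $ lies in $A$ by (a). Replace $u$ by $u_1$. This can be repeated only finitely often, so we may assume that $u$ is transcendental modulo every homogeneous prime $\pi $. Then $\pi B\cap A[u]=\pi A[u]$ for all such $\pi $. Cancelling the prime factors of the denominators one at a time, we get $B=A[u]$.
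\end{proof}

\begin{prop}\label{prop:coord}
Let $k$ be algebraically closed and uncountable, and $f\in k[z_1,z_2]$ a line. If there exist $K$ and $\phi $ as in Theorem~{\rm \ref{thm:curves}}, then $f$ is a coordinate.
\end{prop}
\begin{proof}
For $\alpha \in k^*$, a factor of $f-\alpha $ is a unit modulo $f$, and hence lies in $k+f\kz $. It is therefore constant or of degree at least $\deg f$. Thus $f-\alpha $ is irreducible for every $\alpha \in k$. Put $E=k(f)$ and $R=E\otimes _{k[f]}\kz $. Then $R$ is a PID with $R^*=E^*$. By Lemma~\ref{lem:RS} for $k[f]\subset \kz $, it suffices to show that $R\simeq E^{[1]}$.

Suppose first that $\phi (f)\in K$. Then $\phi (f)=f$ by (\ref{eq:phi}), so $\phi $ induces a homomorphism $K\otimes _ER\to K[s]$ of $K$-algebras whose image is not $K$. The extension $k(\z )/E$ is separable, since $df\neq 0$. Moreover, $E$ is algebraically closed in $k(\z )$, since $R$ is normal and $R^*=E^*$. Hence $K\otimes _ER$ is a one-dimensional domain, and our homomorphism is injective. As $K/E$ is separable, $K\otimes _ER$ is normal. The two classical facts now give $K\otimes _ER\simeq K^{[1]}$, and then $R\simeq E^{[1]}$.

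Suppose next that $\deg _s\phi (f)=1$, so that $K[s]=K[\phi (f)]$. Note that $\phi $ is injective by (\ref{eq:phi}). For a suitable $k$-variety $Y$ with function field $K$, it defines a dominant morphism $\psi :Y\times \A ^1\to \A ^2$ such that $f\circ \psi $ is the second projection. Each $k$-point of $Y$ gives a section of $f:\A ^2\to \A ^1$. These sections cover the $k$-points of a dense open subset of $\A ^2$, so uncountably many of them are distinct. Thus the regular projective model $X$ of $R$ over $E$ has uncountably many rational points. On the other hand, $\Pic X$ is generated by the finitely many points at infinity, since $R$ is a PID. Hence two distinct rational points are linearly equivalent, and $X\simeq {\bf P}^1_E$. There is only one point at infinity because $R^*=E^*$, and it has degree one because $\Pic R=0$. Therefore $R\simeq E^{[1]}$.
\end{proof}

We turn to Theorem~\ref{thm:main}. If $\kz =k[f,f']$, then $S(f)=k[x,y,f']$. Conversely, assume that $S(f)\simeq k^{[3]}$. By Lemma~\ref{lem:line}, we may write $\kz /(f)=k[w]$. By Theorem~\ref{thm:curves} and Proposition~\ref{prop:coord}, $f$ is a coordinate over an uncountable algebraically closed extension of $k$.

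Let $\zeta _l\in k[w]$ be the image of $z_l$. If neither $\zeta _1$ nor $\zeta _2$ is constant, then $\deg \zeta _1=\deg _{z_2}f$ and $\deg \zeta _2=\deg _{z_1}f$. One of the two partial degrees of a coordinate divides the other; this is a standard consequence of van der Kulk's theorem~\cite{vdK}. Say $\deg \zeta _2=j\deg \zeta _1$. Replacing $z_2$ by $z_2-\alpha z_1^j$ with a suitable $\alpha \in k$, we lower $\deg \zeta _2$. After finitely many such steps, some $\zeta _l$ is constant. Then $f$ is a scalar multiple of $z_l-\zeta _l$, and so is a coordinate over $k$. This proves Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:lin}}\label{sect:lin}

Let $B=k[F_1,F_2,F_3]=\bigoplus _{i\in \Z }B_i$ be a polynomial ring with a nontrivial grading. Let $I_+$ and $I_-$ be the ideals generated by the homogeneous elements of positive and of negative degree, respectively. Put $I=I_++I_-$ and $C=B/I$, so that $\spec C$ is the fixed locus. By Bia\l ynicki-Birula~\cite{BB} (see \cite{Hesselink} for an arbitrary base), $C$ is smooth over $k$. Moreover, $B/I_-$ and $B/I_+$ are isomorphic, as graded algebras, to the symmetric algebras over $C$ of the positive and the negative part of the projective module $I/I^2$, respectively.

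For a large prime $\ell $, the fixed points of $\Gm $ over $\bar k$ are those of its subgroup of order $\ell $. By Smith theory \cite[Theorem 7.5]{Serre}, they form a variety with the \'etale $\Z /\ell $-cohomology of a point. Hence $C$ is geometrically integral. In particular, $C=k$ if $\dim C=0$, and $\bar k\otimes C\simeq \bar k^{[1]}$ if $\dim C=1$.

The case $I_-=0$ is known, and goes as follows. Here $C=B_0$ is a UFD of dimension at most two. Either $I/I^2$ has rank one or $C$ is a PID, so $I/I^2$ has a homogeneous basis. Thus $B$ is a polynomial ring over $B_0$ in homogeneous variables, and $B_0$ is a polynomial ring by the cancellation theorems in dimensions one and two (\cite{AEH}, \cite{BG}). The case $I_+=0$ is symmetric.

From now on, $I_+$ and $I_-$ are nonzero. After reversing the grading if necessary, we are in one of the following cases.

\smallskip
\noindent (A) $C=k$, and the degrees of $I/I^2$ are $-a,b,c$, where $a>0$ and $0<b\leq c$.

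\noindent (B) $\dim C=1$, and the degrees of $I/I^2$ are $-a,b$, where $0<b\leq a$.
\smallskip

\noindent In both cases, $B/I_-$ is geometrically integral of dimension two. Hence $I_-=yB$ for a homogeneous prime element $y$. It generates the negative part of $I/I^2$, so $\deg y=-a$ and $B/I_+=C[y]$.

\begin{lem}\label{lem:Ga}
There is a nontrivial $\Ga $-action on $B$ whose invariant ring is $A=k[y,g]$, with $g$ homogeneous and $\deg g\geq 0$. Moreover, $B\subset Q(A)[u]$ for a homogeneous $u\in B$ transcendental over $A$.
\end{lem}
\begin{proof}
We may assume that the lowest homogeneous component of $F_1$ has negative degree. Let $\sigma :B\to B[s]$ be the $\Ga $-action fixing $F_1,F_2$ and sending $F_3$ to $F_3+s$. Choose finitely many homogeneous generators $b_i$ of $B$. Give $s$ the least rational degree for which no $\sigma (b_i)$ has a component of degree less than $\deg b_i$. For homogeneous $h\in B$, let $\bar\sigma (h)$ be the component of $\sigma (h)$ of degree $\deg h$. This is the homogenization of \cite{DHM}. It is a nontrivial $\Ga $-action, and it fixes the lowest component of each invariant of $\sigma $.

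The invariant ring $A$ of $\bar\sigma $ is graded. As for any nontrivial $\Ga $-action, $A$ is factorially closed in $B$, and $B\subset Q(A)[u]=Q(A)^{[1]}$ whenever $\deg _s\bar\sigma (u)$ is positive and minimal (cf.~\cite{Crachiola}). Replacing $u$ by one of its components, we may take it homogeneous. Since $y$ divides the lowest component of $F_1$, we have $y\in A$.

The ring $A$ is a UFD of transcendence degree two, generated by its homogeneous prime elements. If $g$ is one of them and is not associated with $y$, then $\deg g\geq 0$ and $g^ay^{\deg g}\in A_0$. Since $y$ is transcendental over $A_0$, the normal ring $A_0$ has transcendence degree one. Hence $A_0=k[w]$ for some $w$. If no homogeneous prime has positive degree, then $A=k[y,w]$.

Otherwise, let $g$ be such a prime, and let $q(w)$ be an irreducible factor of $g^ay^{\deg g}$ in $k[w]$. Up to a scalar, $q(w)=g^iy^j$, and $i,j>0$ because its degree is zero. So $q(w)$ generates the ideal $yB\cap k[w]$, which does not depend on $g$. It follows that $g$ is unique up to a scalar. Since $k[w]/(q)$ embeds in the geometrically integral ring $B/yB$, the polynomial $q$ is linear. Thus $w\in k[y,g]$, and $A=k[y,g]$.
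\end{proof}

Put $A'=A[y^{-1}]$ and $B'=B[y^{-1}]$.

\begin{prop}\label{prop:local}
We have $B'=k[y^{\pm 1},g,u]$ for some homogeneous $u\in B'$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:RS} to $A'\subset B'$. Condition (a) holds since $A$ is factorially closed in $B$. To check (b), assume first that $k$ is algebraically closed. Up to a unit, a homogeneous prime $\pi $ of $A'$ has one of the following forms:

\smallskip
\noindent (1) $\pi =g-\alpha $ with $\alpha \in k$ and $\deg g=0$, or $\pi =g$ with $\deg g>0$;

\noindent (2) $\pi =g^iy^j-\alpha $ with $\alpha \in k^*$, where $i,j>0$ are coprime and $\deg g^iy^j=0$.
\smallskip

\noindent We have $A'/\pi A'=k[v^{\pm 1}]$ for a Laurent monomial $v$ in $y,g$ of nonzero degree, and we take $v=y$ in case (1).

Let $\beta \neq 0$ be a homogeneous element of $B'/\pi B'$ algebraic over $k[v^{\pm 1}]$. A Laurent monomial in $v,\beta $ of degree zero is algebraic over $k$, as one sees by taking a homogeneous component of an algebraic relation. So it lies in $k^*$, and in particular $\beta $ is a unit. If $\deg v$ divides $\deg \beta $, it follows that $\beta \in k[v^{\pm 1}]$. Otherwise, $v$ is an $e$-th power in $B'/\pi B'$, where $e=|\deg v|/\gcd (\deg v,\deg \beta )>1$. We show that the latter is impossible.

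In case (1), $\pi $ vanishes at a point of $\spec C$. This is clear if $\deg g>0$. If $\deg g=0$, then the image of $g$ in $(B/yB)_0=C$ is not constant, because $yB\cap A=yA$. Hence $C\simeq k^{[1]}$, and $g-\alpha $ has a zero. Such a point gives a homomorphism $B\to C[y]\to k[y]$ which kills $\pi $. It induces a map $B'/\pi B'\to k[y^{\pm 1}]$, so $v=y$ is not an $e$-th power.

In case (2), suppose that $v$ is an $e$-th power modulo $\pi $, and consider the symbol $\{ \pi ,v\} \in K_2(Q(B))/e$. Its tame symbol at $\pi $ is $v^{\pm 1}$, and its tame symbols at $y$ and $g$ are powers of $-\alpha $. Thus its tame symbols at all prime elements of $B$ are $e$-th powers. Milnor's split exact sequence \cite[Theorem 2.3]{Milnor}
$$
0\to K_2(E)\to K_2(E(T))\to \bigoplus _{q}(E[T]/(q))^*\to 0,
$$
where $E$ is a field and $q$ runs through the monic irreducible polynomials, remains exact modulo $e$. Applying it with $T=F_3,F_2,F_1$ in turn, we see that $\{ \pi ,v\} $ comes from $K_2(k)/e$. However, $Q(B)=Q(A)(u)$ for $u$ as in Lemma~\ref{lem:Ga}. The Gauss extension of the $\pi $-adic valuation of $Q(A)$ is trivial on $k$, and its residue field is the rational function field $k(v,u)$. The tame symbol at this valuation is $v^{\pm 1}$, which is not an $e$-th power there. This contradiction proves (b), and the proposition, when $k=\bar k$.

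For general $k$, taking invariants commutes with extension of scalars. So $\bar k\otimes B'$ is a polynomial ring over $\bar k\otimes A'$. Hence $B'/\pi B'$ is faithfully flat over $A'/\pi A'$, with geometrically integral generic fiber. This again implies (b).
\end{proof}

It remains to pass from $B'$ to $B$. From here on, $(g,u)$ denotes any pair of homogeneous elements with $B'=k[y^{\pm 1},g,u]$. If $g,u$ lie in $B$ and are algebraically independent modulo $y$, then $yB\cap k[y,g,u]=y\,k[y,g,u]$. Hence $B=k[y,g,u]$, and the action is linearizable.

Consider case (A). We have $B/I_+=k[y]$, and $B/yB$ is a polynomial ring in the images of homogeneous elements $x_1,x_2\in B$ of degrees $b,c$. By the graded Nakayama lemma, $x_1,x_2$ form a basis of the rank two projective $k[y]$-module $I_+/I_+^2$. Subtracting homogeneous elements of $k[y^{\pm 1}]$ from $g,u$ and multiplying by powers of $y$, we may assume that $g,u\in I_+\sm yB$. Then they have positive degrees, and they generate $I_+B'$. So they form a basis of $(I_+/I_+^2)[y^{-1}]$.

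One of them, say $g$, has a nonzero $x_1$-coordinate in $I_+/I_+^2$. As $\deg y<0$, this gives $\deg g\leq b$. Hence $\deg g=b$, and $g$ is a nonzero linear form in $x_1,x_2$ modulo $y$. We may therefore choose $x_1,x_2$ so that $x_1=g$. Then $u$ has a nonzero $x_2$-coordinate, so $\deg u\leq c$. Keeping $g$ fixed, choose $u\in I_+\sm yB$ of the largest possible degree. If $u$ belonged to $k[g]$ modulo $y$, we could write $u-\alpha g^i=y^ju'$ with $\alpha \in k$, $i,j\geq 1$ and $u'\in I_+\sm yB$, contrary to the maximality. Thus $g,u$ are algebraically independent modulo $y$, as required.

Consider case (B). By symmetry, $I_+=xB$ for a homogeneous prime $x$ of degree $b$, and we have $B/xB=C[y]$ and $B/yB=C[x]$. Multiplying by powers of $y$, we may assume that $g,u\in B\sm yB$. They are prime in $B'$, and so in $B$. Hence each of them has degree zero or is a scalar multiple of $x$.

Suppose that one of them is a multiple of $x$, say $g=x$. Then $\deg u=0$, and $C[y^{\pm 1}]=B'/xB'=k[y^{\pm 1},u]$. So the image of $u$ generates $C$, and the images of $g,u$ generate $B/yB$, as required.

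Finally, suppose that $\deg g=\deg u=0$. Then $B_0=k[g,u]$, and all degrees occurring in $B$ are multiples of $a$. Since $0<b\leq a$, we get $a=b$. From $I_+=xB$ and $I_-=yB$, we obtain $B_{aj}=x^jB_0$ and $B_{-aj}=y^jB_0$ for $j\geq 0$. Therefore $B\simeq S(f)$, where $f=xy\in k[g,u]$. By Theorem~\ref{thm:main}, we have $B_0=k[f,f']$ for some $f'$. Hence $B=k[x,y,f']$, and Theorem~\ref{thm:lin} is proved.

\section{Remarks on $\Ga $-invariants and loop spaces}\label{sect:rmk}

The Makar-Limanov invariant of a domain is the intersection of the invariant rings of its $\Ga $-actions. The Derksen invariant is the subring generated by the invariant rings of the nontrivial ones. These are the tools of \cite{G1} and \cite{G2}. Let $f$ be a nontrivial line. The substitution $z_1\mapsto z_1+xs$ defines a $\Ga $-action on $S(f)$ with invariant ring $k[x,z_2]$. In the same way, $k[x,z_1]$, $k[y,z_1]$ and $k[y,z_2]$ are invariant rings. These four rings intersect in $k$ and generate $S(f)$. So neither invariant distinguishes the rings of Corollary~\ref{cor:cancel} from $k^{[3]}$.

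The argument of Section~\ref{sect:curves} was suggested by symplectic topology, although it uses no result from that subject. Symplectic cohomology vanishes for ${\bf C}^n$, and Floer theory can detect exotic structures on Euclidean space, as in Seidel--Smith~\cite{SS}. The class $[Z_0]$ plays the role of the unit, and Lemma~\ref{lem:vanish} that of the vanishing theorem. For smooth affine complex varieties, Budur~\cite{Budur} has constructed a ${\bf Q}$-algebra from formal loops, and conjectures that it is symplectic cohomology. Iterating Lemma~\ref{lem:pascal} (ii) produces binomial multiplicities, which are familiar for jet schemes of normal crossing divisors~\cite{Yuen}. They correspond to powers of the wall-crossing factor $1+\xi $ in mirror symmetry for $xy=f$ (cf.~\cite{AAK}), and $\Phi $ corresponds to putting $\xi =-1$. We work with integral cycles because separability comes from the nonvanishing of $\Phi ([Z_0])$ modulo $p$.

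In Lemma~\ref{lem:Ga}, we used an invariant whose initial form has negative degree. This device comes from Derksen's proof~\cite{Derksen} of Makar-Limanov's theorem that the Russell cubic is not an affine space; see also \cite{Crachiola}.

Lastly, Theorem~\ref{thm:lin} does not extend to higher dimensions when $p>0$. Let $f$ be a nontrivial line and $j\geq 1$. Grade $S(f)^{[j]}\simeq k^{[3+j]}$ by giving degree zero to $S(f)$ and degree one to the new variables. The fixed locus is $\spec S(f)$, which is not an affine space, so the action is not linearizable.

\end{document}
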